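\documentclass[twoside,reqno,12pt]{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\Tb}{\overline{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[First order perturbations in the plane]{Global identifiability of rough first order perturbations of the Laplacian in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inverse boundary problem for first order perturbations of the Laplacian in dimension two. We prove that the Cauchy data determine the perturbation up to gauge as soon as the first order coefficients are in $L^p$ and the potential is in $L^{p/2}$ for some $p>2$. The coefficients may be large, complex and matrix-valued. The Laplacian may be that of an unknown measurable metric, whose conformal class is then recovered up to a change of variables. In particular, the planar magnetic Schr\"odinger problem is solved for magnetic potentials in $L^p$, $p>2$, and the exponent $2$ cannot be lowered. As an application, we identify a planar moving fluid with merely bounded measurable sound speed, velocity and absorption.
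\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega\subset\R^2$ be a bounded connected open set with Lipschitz boundary, filled with a fluid of sound speed $c$, density $\rho$, velocity $v$ and absorption $\alpha$. At a frequency $\omega>0$, the amplitude of the acoustic pressure is modelled by
\begin{equation}\label{eq_fluid}
(-\Delta-2iA\cdot\nabla+q)u=0\quad\text{in}\quad\Omega,
\end{equation}
where
\begin{equation}\label{eq_fluid_coeff}
A=\frac{\omega v}{c^2}+\frac i2\frac{\nabla\rho}{\rho},\qquad
q=-\frac{\omega^2}{c^2}-2i\omega\frac{\alpha}{c},\qquad
\alpha=\omega^{\zeta(x)}\alpha_0(x).
\end{equation}
Agaltsov \cite{Ag} and Agaltsov and Novikov \cite{AN} recovered the fluid parameters from boundary measurements by rewriting \eqref{eq_fluid} as a magnetic Schr\"odinger equation. This moves $\nabla\cdot A$ into the potential, and so requires differentiable parameters. Liu \cite{Liu} worked with \eqref{eq_fluid} as it stands and allowed $A\in H^1\cap L^\infty$, but only in dimensions $n\ge3$. In the plane, where the inverse problem is formally determined, uniqueness has to our knowledge been open even for the magnetic Schr\"odinger operator with bounded potentials. We settle this problem for a general class of operators.

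Let $m\ge1$ and $2<p<\infty$. For $\C^m$-valued functions $u$, consider
\begin{equation}\label{eq_L}
Lu=-\nabla\cdot(\sigma\nabla u)+V\cdot\nabla u+\nabla\cdot(Wu)+qu,
\end{equation}
where $V=(V^1,V^2)$ and $W=(W^1,W^2)$, under the following hypothesis.

\textbf{Assumption A.} We have $V^j,W^j\in L^p(\Omega;\C^{m\times m})$ and $q\in L^{p/2}(\Omega;\C^{m\times m})$. The $2\times2$ matrix $\sigma$ is real, symmetric, positive definite, bounded and measurable, and $\det\sigma=1$.

Such $\sigma$ are the matrices $\sqrt{\det g}\,g^{-1}$ associated with uniformly elliptic measurable Riemannian metrics $g$. The result is new already when $m=1$ and $\sigma=I$. By Sobolev embedding, the bilinear form
\[
\B(u,\varphi)=\int_\Omega\big(\sigma^{jk}\p_ku\cdot\p_j\varphi+V^j\p_ju\cdot\varphi-W^ju\cdot\p_j\varphi+qu\cdot\varphi\big)dx
\]
is bounded on $H^1(\Omega;\C^m)$. Repeated indices are summed, and the dot involves no complex conjugation. If $u\in H^1(\Omega;\C^m)$ solves $Lu=0$, we define $Nu\in H^{-1/2}(\p\Omega;\C^m)$ by $\langle Nu,\varphi|_{\p\Omega}\rangle=\B(u,\varphi)$. The set of Cauchy data is
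\[
C_L=\{(u|_{\p\Omega},Nu):u\in H^1(\Omega;\C^m),\ Lu=0\text{ in }\Omega\}.
\]
When the Dirichlet problem is well posed, this is the graph of the Dirichlet--to--Neumann map. We do not assume that it is. Throughout, we extend $L$ to $\R^2$ by setting $\sigma=I$ and $V=W=q=0$ outside $\Omega$.

The set $C_L$ is unchanged by gauge transformations and by changes of variables that are trivial outside $\Omega$. Our main theorem says that nothing else is lost. We write $\GL_m=\GL_m(\C)$, and $G^{-T}$ for the inverse transpose of $G$.

\begin{thm}\label{thm_main}
Let $L_1$, $L_2$ satisfy Assumption A, and suppose that $C_{L_1}=C_{L_2}$. Then there are a quasiconformal homeomorphism $\Phi$ of $\R^2$ and a function $G\in W^{1,s}_{\loc}(\R^2;\GL_m)$, for some $s>2$, such that $\Phi(x)=x$ and $G(x)=I$ for $x\notin\Omega$, and
\begin{equation}\label{eq_equiv}
\B_2(u,\varphi)=\B_1\big(G\,(u\circ\Phi),\,G^{-T}(\varphi\circ\Phi)\big),\qquad u,\varphi\in H^1(\Omega;\C^m).
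\end{equation}
If $\sigma_1=\sigma_2$, then $\Phi$ is the identity and $L_2=G^{-1}L_1G$ in $\R^2$. If $\sigma_1=\sigma_2=I$, one may take $s=p$.
\end{thm}

The first consequence concerns the magnetic Schr\"odinger operator and its nonabelian version,
\[
H_{A,q}=-(\nabla+iA)^2+q,\qquad q=q^0+\nabla\cdot E.
\]
Here $A,E\in L^p$ and $q^0\in L^{p/2}$ are matrix-valued and vanish outside $\Omega$. Thus $q$ may be a distribution, such as a delta potential on a curve. This operator has the form \eqref{eq_L} with $V=-iA-E$, $W=-iA+E$ and potential $A\cdot A+q^0$.

\begin{cor}\label{cor_magnetic}
If $H_{A_1,q_1}$ and $H_{A_2,q_2}$ have the same Cauchy data, then there is $G\in W^{1,p}_{\loc}(\R^2;\GL_m)$, equal to $I$ outside $\Omega$, such that
\[
A_2=G^{-1}A_1G-iG^{-1}\nabla G,\qquad q_2=G^{-1}q_1G.
\]
If $A_1$ and $A_2$ are Hermitian, then $G$ is unitary. If $m=1$, then $\curl A_1=\curl A_2$ and $q_1=q_2$.
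\end{cor}

\textbf{Remark.} The exponent $2$ cannot be lowered, because of the Aharonov--Bohm potentials of integer flux. Take a segment $[z_1,z_2]\subset\Omega$ and a real $\eta\in C_0^\infty(\Omega)$ equal to $1$ near it. Put $G=\exp(i\eta\arg\frac{z-z_1}{z-z_2})$ and $A=-iG^{-1}\nabla G$. Then $A\in L^p$ for all $p<2$, and $\curl A=2\pi(\delta_{z_1}-\delta_{z_2})$. Yet $H_{A,0}=G^{-1}(-\Delta)G$, with its natural form domain $G^{-1}H^1(\Omega)$, has the Cauchy data of the Laplacian. We do not decide the endpoint $p=2$.

For scalar operators of the form \eqref{eq_fluid}, the gauge can often be removed.

\begin{cor}\label{cor_drift}
Let $A_j\in L^p(\Omega;\C^2)$ and $q_j\in L^{p/2}(\Omega;\C)$, and suppose that the operators $-\Delta-2iA_j\cdot\nabla+q_j$, $j=1,2$, have the same Cauchy data. Assume either that all four coefficients are real, or that $q_1=q_2$. Then $A_1=A_2$ and $q_1=q_2$.
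\end{cor}

We now come back to the moving fluid. We assume that the parameters are real and satisfy
\begin{equation}\label{eq_fluid_reg}
\begin{gathered}
c_j,\ v_j,\ \alpha_{0,j},\ \zeta_j\in L^\infty(\Omega),\qquad \rho_j\in W^{1,p}(\Omega),\\
c_j\ge c_0>0,\qquad\rho_j\ge\rho_0>0,\qquad\zeta_j\ne0\ \text{a.e.}
\end{gathered}
\end{equation}
In particular, arbitrary jumps of the sound speed and of the velocity are allowed.

\begin{cor}\label{cor_fluid}
Consider two fluids satisfying \eqref{eq_fluid_reg}. Suppose that the Cauchy data of \eqref{eq_fluid}, \eqref{eq_fluid_coeff} agree in one of the following situations:
\begin{itemize}
\item[(i)] at one frequency, if $\alpha_1=\alpha_2=0$ and $\rho_1/\rho_2$ is constant;
\item[(ii)] at two distinct frequencies, if $\alpha_1=\alpha_2=0$;
\item[(iii)] at three distinct frequencies.
\end{itemize}
Then $c_1=c_2$, $v_1=v_2$, $\alpha_1=\alpha_2$, and $\rho_1/\rho_2$ is constant.
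\end{cor}

Let us place these results among earlier work on three planar problems. For the Schr\"odinger operator $-\Delta+q$, global uniqueness is due to Bukhgeim \cite{Bu}. It was extended to $q\in L^r$ for $r>2$ in \cite{BIY}, for $r>4/3$ in \cite{BTW}, and recently for $r>1$ by C\^arstea and Wang \cite{CW}. Corollary \ref{cor_magnetic} contains these uniqueness statements as the case $m=1$, $A=E=0$.

With a magnetic potential, the closest results are those of Guillarmou and Tzou \cite{GT}, for $A\in W^{2,p}$ and $q\in W^{1,p}$, and of Albin, Guillarmou, Tzou and Uhlmann \cite{AGTU}, for systems, under conditions which force the connection to be continuous. Imanuvilov, Uhlmann and Yamamoto \cite{IUY} treated general second order operators whose coefficients have several derivatives. These papers cover Riemann surfaces or partial data, which we do not consider. In dimensions $n\ge3$, bounded magnetic potentials were handled by Krupchyk and Uhlmann \cite{KU}, and certain small unbounded ones in dimension three by Haberman \cite{Ha}.

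Rough coefficients have been accessible in the plane for equations without a zeroth order term. Cheng and Yamamoto \cite{CY} determined a real drift in $L^p$, $p>2$. Real conductivities were recovered in \cite{Na}, \cite{BU}, \cite{AP}, \cite{APL} and \cite{NRT}, and complex Lipschitz ones in \cite{LTV}. Because we normalize $\det\sigma=1$, Theorem \ref{thm_main} does not contain the results on discontinuous conductivities.

As in \cite{Liu}, see also \cite{KU2}, we work with the drift form \eqref{eq_fluid}, which is better suited to rough coefficients than the magnetic form. We reverse the classical reduction and bring every operator \eqref{eq_L} to drift form. We then remove the potential altogether, by dividing by a solution. Division by a positive solution is a familiar device, see \cite{Na}, but our operators need not have one. We show instead that the exponentially growing solutions of Faddeev type are invertible at every point once the complex frequency is large. Their uniqueness forces the solutions belonging to $L_1$ and $L_2$ to agree outside $\Omega$, so the division preserves the equality of the data. What remains is a Dirac system with $L^p$ potentials, to which Bukhgeim's quadratic phases apply. Complex geometric optics solutions without zeros have been used for another purpose in hybrid imaging \cite{BalU}.

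Section \ref{sec_CGO} constructs the two families of solutions, with linear and with quadratic phases. Section \ref{sec_main} contains the proofs of Theorem \ref{thm_main} and Corollary \ref{cor_magnetic}. In Section \ref{sec_fluid} we remove the gauge, along the lines of \cite{AN} and \cite{Liu}. Appendix \ref{sec_app} collects three facts about Cauchy--Riemann systems.

\section{Construction of complex geometric optics solutions}\label{sec_CGO}

We identify $\R^2$ with $\C$ and write $\p=\frac12(\p_1-i\p_2)$ and $\db=\frac12(\p_1+i\p_2)$. Let
\[
Th=\frac1{\pi z}*h,\qquad \Tb h=\frac1{\pi\bar z}*h,\qquad S=\p T,
\]
so that $\db Th=\p\Tb h=h$. Functions on a disc $B$ are extended by zero. We use the following standard facts, see \cite[Chapter 4]{AIM}. For $1<r<\infty$, the operator $S$ is bounded on $L^r(\C)$, and $T,\Tb:L^r(B)\to W^{1,r}(B)$ are bounded. Hence $T$ and $\Tb$ are compact from $L^r(B)$ to $L^{r_1}(B)$ when $1/r_1>1/r-1/2$, and to $C(\overline B)$ when $r>2$. They also map $L^p(\C)\cap L^{3/2}(\C)$ boundedly into the space $C_\infty$ of continuous functions tending to zero at infinity.

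Multiplying by an $L^p$ function and then gaining one derivative lowers the reciprocal of the Lebesgue exponent by $\frac12-\frac1p>0$. Iteration shows that $H^1_{\loc}$ solutions of $-\Delta u+X\cdot\nabla u+\kappa u=0$, with $X,\kappa\in L^p_{\loc}$, belong to $W^{2,p}_{\loc}$.

In this section $L$ is an operator \eqref{eq_L} on $\R^2$ with $\sigma=I$ and compactly supported $V,W\in L^p$, $q\in L^{p/2}$. Its form $\B$ is an integral over $\R^2$. We define matrices $a$ and $b$ by
\begin{equation}\label{eq_ab}
(V+W)\cdot\nabla=4(a\p+b\db),
\end{equation}
so that $4a=(V+W)^1+i(V+W)^2$ and $4b=(V+W)^1-i(V+W)^2$. For a matrix function $U$, we denote by $L(U)$ the result of applying $L$ to each column. Multiplication by an element of $W^{1,p}_{\loc}(\C;\GL_m)$ is an isomorphism of $H^1_{\loc}$.

\begin{lem}\label{lem_conj}
Let $U\in W^{1,p}_{\loc}(\C;\GL_m)$. For smooth $w$ we have
\begin{equation}\label{eq_conj}
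\begin{gathered}
U^{-1}L(Uw)=-\Delta w+X\cdot\nabla w+U^{-1}L(U)w,\\
X=U^{-1}\big((V+W)U-2\nabla U\big).
\end{gathered}
\end{equation}
If $L(U)\in L^p_{\loc}$, this holds for all $w\in H^1_{\loc}$.
\end{lem}

\begin{proof}
Let $U_l$ be the columns of $U$, and let $\psi\in W^{1,p}$ have compact support. The product rule gives
\[
\B(Uw,\psi)=\sum_l\B(U_l,w_l\psi)+\int U\p_jw\cdot\p_j\psi+\int\big((V^j+W^j)U-\p_jU\big)\p_jw\cdot\psi.
\]
Take $\psi=U^{-T}\varphi$ with $\varphi\in C_0^\infty$. Then $U\p_jw\cdot\p_j\psi=\p_jw\cdot\p_j\varphi-(\p_jU)\p_jw\cdot\psi$, which proves \eqref{eq_conj}. The last assertion follows by density.
\end{proof}

In the notation \eqref{eq_ab}, we have $X\cdot\nabla=4(a^U\p+b^U\db)$, where
\begin{equation}\label{eq_abU}
a^U=U^{-1}(aU-\db U),\qquad b^U=U^{-1}(bU-\p U).
\end{equation}
Consequently $w\mapsto U^{-1}w$ takes the solutions of $\db w=aw$ to those of $\db w=a^Uw$, and the solutions of $\p w=bw$ to those of $\p w=b^Uw$.

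We first bring $L$ to the form \eqref{eq_fluid}.

\begin{lem}\label{lem_drift}
There is $G_0\in W^{1,p}_{\loc}(\C;\GL_m)$, equal to $I$ outside a compact set, such that $G_0^{-1}LG_0=-\Delta+X\cdot\nabla+\kappa$ with compactly supported $X,\kappa\in L^p$.
\end{lem}

\begin{proof}
For $\lambda\ge1$, give $W^{1,p}(\R^2)$ the norm $\|R\|_{(\lambda)}=\lambda\|R\|_{L^p}+\|\nabla R\|_{L^p}$, and put $\delta=1-2/p$. Morrey's inequality, Mikhlin's theorem and Young's inequality give, after scaling,
\begin{gather*}
\|R\|_{L^\infty}\le C\lambda^{-\delta}\|R\|_{(\lambda)},\qquad
\|(\lambda^2-\Delta)^{-1}\nabla\cdot E\|_{(\lambda)}\le C\|E\|_{L^p},\\
\|(\lambda^2-\Delta)^{-1}h\|_{(\lambda)}\le C\lambda^{-\delta}\|h\|_{L^{p/2}}.
\end{gather*}
So the map $R\mapsto(\lambda^2-\Delta)^{-1}(V\cdot\nabla R+\nabla\cdot(WR)+qR)$ has norm $\mathcal O(\lambda^{-\delta})$. For large $\lambda$, a Neumann series gives a matrix solution of
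\[
L(R)+\lambda^2R=-\nabla\cdot W-q
\]
with $\|R\|_{(\lambda)}=\mathcal O(1)$. Fix $\lambda$ so large that $\|R\|_{L^\infty}\le1/2$. Let $\eta\in C_0^\infty$, $0\le\eta\le1$, be equal to $1$ near the supports of $V,W,q$, and put $G_0=I+\eta R$. Then $G_0$ is invertible and
\[
L(G_0)=-\lambda^2\eta R-2\nabla\eta\cdot\nabla R-(\Delta\eta)R\in L^p.
\]
Lemma \ref{lem_conj} completes the proof.
\end{proof}

The decay of the remainders will come from the following observation.

\begin{lem}\label{lem_compact}
Let $1<r<\infty$. Let $K_1$ be a compact operator defined on $L^r(B)$, and let $K_2$ be a compact operator with values in $L^r(B)$. If the scalar functions $\chi_l$ satisfy $|\chi_l|=1$ and tend to zero weak$^*$ in $L^\infty(B)$, then $\|K_1\chi_lK_2\|\to0$.
\end{lem}

\begin{proof}
For $h\in L^r(B)$ we have $\chi_lh\to0$ weakly, so $K_1\chi_lh\to0$ in norm. The operators $K_1\chi_l$ are uniformly bounded, so the convergence is uniform on the image of the unit ball under $K_2$.
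\end{proof}

We call $L$ \emph{nondegenerate} if neither $\db w=aw$ nor $\p w=bw$ has a nonzero $\C^m$-valued solution in $C_\infty$. Let $B$ be a disc containing the supports of the coefficients. Setting $w=Th$ or $w=\Tb h$ and using the Fredholm alternative, we see that nondegeneracy means that
\begin{equation}\label{eq_nondeg}
I-aT\quad\text{and}\quad I-b\Tb\quad\text{are invertible on }L^p(B;\C^m).
\end{equation}
When $m=1$ this always holds, since $e^{-Ta}w$, respectively $e^{-\Tb b}w$, is then holomorphic, respectively antiholomorphic.

\begin{prop}\label{prop_linear}
Let $L$ be nondegenerate. For every $\tau\in\C$ with $|\tau|$ large enough, there is a unique matrix function $U_\tau\in H^1_{\loc}(\C)$ such that
\[
L(U_\tau)=0,\qquad M_\tau:=e^{-\tau z}U_\tau\to I\quad\text{as}\quad|z|\to\infty.
\]
It belongs to $W^{1,p}_{\loc}(\C;\GL_m)$, and $M_\tau$ and $M_\tau^{-1}$ are bounded uniformly in $z$ and $\tau$. As $|\tau|\to\infty$, the functions $M_\tau$ converge uniformly to a solution $P\in W^{1,p}_{\loc}(\C;\GL_m)$ of $\db P=aP$.
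\end{prop}

\begin{proof}
By \eqref{eq_abU}, the hypothesis and the conclusions are invariant under the gauge transformation of Lemma \ref{lem_drift}. We may therefore assume that the equation is
\begin{equation}\label{eq_complex}
\p\db U=a\p U+b\db U+\kappa U,
\end{equation}
with $a,b,\kappa\in L^p$ supported in a disc $B$.

Let $e_\tau=e^{\tau z-\bar\tau\bar z}$, which has modulus one, and let $T_\tau=\bar e_\tau\Tb e_\tau$. Then $(\p+\tau)T_\tau h=h$, and the norm of $T_\tau:L^p\cap L^{3/2}\to C_\infty$ does not depend on $\tau$. For $h\in C_0^\infty$ we have $\tau T_\tau h=h-T_\tau\p h$. By density,
\begin{equation}\label{eq_RL}
\|T_\tau h\|_{L^\infty}\to0\quad\text{as}\quad|\tau|\to\infty,\qquad h\in L^p\cap L^{3/2}.
\end{equation}
We shall also use Liouville's theorem in the following form. Let $k$ be a finite sum of derivatives of functions in $C_\infty$. If $\db k=0$ or $(\p+\tau)k=0$, then $k=0$. Indeed, after mollification $k$ tends to zero at infinity, and either $k$ is holomorphic or $e_\tau k$ is antiholomorphic.

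Define
\[
E_\tau=T-T_\tau S:L^p(B)\to C_\infty.
\]
These operators are bounded uniformly in $\tau$. Since $\p T=S$ and $\db S=\p$, we have
\begin{equation}\label{eq_E}
(\p+\tau)E_\tau h=\tau Th,\qquad(\p+\tau)\db E_\tau h=\tau h,\qquad\db E_\tau h=\tau T_\tau h.
\end{equation}
The third identity follows from the second by Liouville's theorem.

Suppose that $U$ solves \eqref{eq_complex} and that $e^{-\tau z}U\to I$ at infinity. Then $U\in W^{2,p}_{\loc}$, and $h=\tau^{-1}e^{-\tau z}\p\db U$ belongs to $L^p(B)$. The function $e^{-\tau z}U-I-E_\tau h$ lies in $C_\infty$ and is annihilated by $(\p+\tau)\db$. Applying Liouville's theorem twice, we get
\begin{equation}\label{eq_ansatz}
U=e^{\tau z}(I+E_\tau h).
\end{equation}
Conversely, \eqref{eq_ansatz} defines an element of $W^{2,p}_{\loc}$ for every $h\in L^p(B)$. By \eqref{eq_E}, it solves \eqref{eq_complex} exactly when
\begin{equation}\label{eq_h}
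\mathcal P_\tau h:=\big(I-aT-bT_\tau-\tau^{-1}\kappa E_\tau\big)h=a+\tau^{-1}\kappa.
\end{equation}

We factor
\[
\mathcal P_\tau=(I-aT)\,\bar e_\tau(I-b\Tb)e_\tau-(aT)\,\bar e_\tau\,(b\Tb)\,e_\tau-\tau^{-1}\kappa E_\tau.
\]
By \eqref{eq_nondeg}, the first term is invertible on $L^p(B)$, and the norm of its inverse is bounded independently of $\tau$. The second term tends to zero in norm, by Lemma \ref{lem_compact} and the Riemann--Lebesgue lemma. The third is $\mathcal O(|\tau|^{-1})$. Hence $\mathcal P_\tau$ has a uniformly bounded inverse for large $|\tau|$. This proves existence and uniqueness.

Let $h_\tau$ be the solution of \eqref{eq_h}, and put $h_\infty=(I-aT)^{-1}a$. By \eqref{eq_RL},
\[
\mathcal P_\tau(h_\tau-h_\infty)=bT_\tau h_\infty+\tau^{-1}\kappa(I+E_\tau h_\infty)\to0\quad\text{in}\quad L^p(B),
\]
so $h_\tau\to h_\infty$. Setting $P=I+Th_\infty$ and using \eqref{eq_RL} again, we obtain
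\[
M_\tau-P=E_\tau(h_\tau-h_\infty)-T_\tau Sh_\infty\to0\quad\text{uniformly on }\C.
\]
We have $\db P=aP$, and therefore $\db\det P=(\tr a)\det P$. Since $\det P\to1$ at infinity, Liouville's theorem gives $\det P=e^{T\tr a}$. Thus $P^{-1}$ is bounded, and so is $M_\tau^{-1}$, uniformly for large $|\tau|$.
\end{proof}

The second family consists of Bukhgeim's solutions \cite{Bu} of the Dirac system
\begin{equation}\label{eq_dirac}
\db f=\mu g,\qquad\p g=\nu f,
\end{equation}
and of the transposed system
\begin{equation}\label{eq_dirac_t}
\db f'=-g'\nu,\qquad\p g'=-f'\mu.
\end{equation}
Here $B$ is a disc and $\mu,\nu\in L^p(B;\C^{m\times m})$. For $z_0\in B$ and $t\ge2$, put
\[
\phi=(z-z_0)^2,\qquad\chi=e^{t(\phi-\bar\phi)},\qquad r=\frac{2p}{p-1}.
\]
Note that $|\chi|=1$, that $\frac1p+\frac2r=1$, and that $2<r<4$. For $k\in L^p(B)$, let
\[
\varepsilon(k)=\varepsilon(k;z_0,t)=\|T(\chi k)\|_{L^r(B)}+\|\Tb(\chi k)\|_{L^r(B)}.
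\]

\begin{prop}\label{prop_quadratic}
Fix $z_0\in B$. For all large $t$, the systems \eqref{eq_dirac} and \eqref{eq_dirac_t} have matrix solutions in $W^{1,p}(B)$ of the form
\[
f=e^{t\phi}(I+f_0),\quad g=e^{t\bar\phi}g_0,\qquad f'=e^{-t\phi}f_0',\quad g'=e^{-t\bar\phi}(I+g_0').
\]
They satisfy
\begin{equation}\label{eq_f0}
f_0=T(\bar\chi\mu g_0),\qquad g_0'=-\Tb(\bar\chi f_0'\mu),
\end{equation}
and the norms of $f_0,g_0,f_0',g_0'$ in $L^r(B)$ are at most $C\varepsilon(\nu)$, with $C$ independent of $t$.
\end{prop}

\begin{proof}
It suffices to solve \eqref{eq_f0} together with $g_0=\Tb(\chi\nu(I+f_0))$ and $f_0'=-T(\chi(I+g_0')\nu)$. Eliminating $f_0$ and $g_0'$, we get
\[
g_0=\Tb(\chi\nu)+\Tb\big(\chi\nu\,T(\bar\chi\mu g_0)\big),\qquad
f_0'=-T(\chi\nu)+T\big(\chi\,\Tb(\bar\chi f_0'\mu)\,\nu\big).
\]
Let $r'$ be the exponent conjugate to $r$. Multiplication by an $L^p$ function maps $L^r$ to $L^{r'}$. Since $r<4$, the operators $T,\Tb:L^{r'}(B)\to L^r(B)$ are compact. The phase of $\chi$ has a single critical point, so $\chi\to0$ weak$^*$ as $t\to\infty$.

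Apply Lemma \ref{lem_compact} on $L^{r'}(B)$, with $K_1=\Tb$ and $K_2=\nu T$. It shows that the operator acting on $g_0$ in the first equation has norm at most $1/2$ on $L^r(B)$ for large $t$. The same argument applies to the second equation. Neumann series give solutions with the stated bounds. Iterating the integral equations shows that they are bounded, and hence that they lie in $W^{1,p}(B)$.
\end{proof}

To estimate $\varepsilon$ we average over the centre $z_0$. Averaging over the centre of the phase appears in \cite{BIY} and \cite{CW}.

\begin{lem}\label{lem_average}
For $k\in L^p(B)$ we have $t\int_B\varepsilon(k;z_0,t)^2dz_0\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
We treat $T$, the case of $\Tb$ being identical. On $B$ we have $T(\chi k)=K*(\chi k)$, where $K=\eta/(\pi z)$ and $\eta\in C_0^\infty$ equals $1$ on $B-B$. Since $K\in L^1$ and $\db K$ is a finite measure, $|\widehat K(\xi)|\le C\langle\xi\rangle^{-1}$.

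Put $k_t=e^{2it\operatorname{Im}z^2}k$ and $z_0^*=(\operatorname{Im}z_0,\operatorname{Re}z_0)$. Expanding the square in $\phi$, we find $|\widehat{\chi k}(\xi)|=|\widehat{k_t}(\xi+4tz_0^*)|$. Plancherel's theorem now gives
\begin{align*}
\int_B\|T(\chi k)\|_{L^2(B)}^2dz_0&\le C\|k\|_{L^2}^2\sup_\xi\int_B\langle\xi-4tz_0^*\rangle^{-2}dz_0\\
&\le C\|k\|_{L^2}^2\,t^{-2}\log t.
\end{align*}
We also have $\|T(\chi k)\|_{L^\infty}\le C\|k\|_{L^p}$. Hence $\int_B\|T(\chi k)\|_{L^r(B)}^rdz_0=\mathcal O(t^{-2}\log t)$. By H\"older's inequality,
\[
\int_B\|T(\chi k)\|_{L^r(B)}^2dz_0=\mathcal O\big((t^{-2}\log t)^{2/r}\big),
\]
which is $o(t^{-1})$ because $r<4$.
\end{proof}

\section{Proof of Theorem \ref{thm_main} and Corollary \ref{cor_magnetic}}\label{sec_main}

We begin with the inverse problem for the Dirac system. Versions with more regular or bounded potentials can be found in \cite{Bu}, \cite{AGTU} and \cite{LTV}.

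\begin{prop}\label{prop_dirac}
Let $\mu_j,\nu_j\in L^p(B;\C^{m\times m})$, $j=1,2$. Suppose that every $W^{1,p}(B)$ solution of \eqref{eq_dirac} with potentials $\mu_1,\nu_1$ agrees near $\p B$ with a $W^{1,p}(B)$ solution of \eqref{eq_dirac} with potentials $\mu_2,\nu_2$. Then $\mu_1=\mu_2$ and $\nu_1=\nu_2$.
\end{prop}

\begin{proof}
Put $\mu=\mu_1-\mu_2$ and $\nu=\nu_1-\nu_2$. Let $(f,g)$ solve \eqref{eq_dirac} with $\mu_1,\nu_1$, and let $(f',g')$ solve \eqref{eq_dirac_t} with $\mu_2,\nu_2$. Then
\[
\db(f'f)+\p(g'g)=f'\mu g+g'\nu f.
\]
The left hand side vanishes if $(f,g)$ is replaced by the solution of the second system which agrees with it near $\p B$. Subtracting and integrating, we obtain
\[
\int_B(f'\mu g+g'\nu f)\,dx=0.
\]
With the solutions of Proposition \ref{prop_quadratic}, this reads
\begin{equation}\label{eq_identity}
\int_B\chi\nu\,dx=-\int_B\big(\bar\chi f_0'\mu g_0+\chi g_0'\nu f_0+\chi\nu f_0+\chi g_0'\nu\big)dx.
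\end{equation}
By H\"older's inequality, the first two terms on the right are $\mathcal O(\varepsilon(\nu_1)\varepsilon(\nu_2))$. For the other two we use \eqref{eq_f0} and the fact that the kernels of $T$ and $\Tb$ are odd:
\[
\int_B\chi\nu f_0=-\int_BT(\chi\nu)\,\bar\chi\mu_1g_0,\qquad
\int_B\chi g_0'\nu=\int_B\bar\chi f_0'\mu_2\,\Tb(\chi\nu).
\]
Since $\varepsilon(\nu)\le\varepsilon(\nu_1)+\varepsilon(\nu_2)$, we conclude that for each $z_0\in B$ and all large $t$,
\begin{equation}\label{eq_bound}
\Big|t\int_B\chi\nu\,dx\Big|\le Ct\big(\varepsilon(\nu_1)^2+\varepsilon(\nu_2)^2\big).
\end{equation}

As a function of $z_0$, the integral $\frac{2t}\pi\int_B\chi\nu\,dx$ is the convolution of $\nu$ with $\frac{2t}\pi e^{4itx_1x_2}$. This convolution is the Fourier multiplier $e^{-i\xi_1\xi_2/(4t)}$, so the integral tends to $\nu$ in $L^2$. By Lemma \ref{lem_average}, we can choose a sequence $t\to\infty$ along which, for almost every $z_0\in B$, the left hand side of \eqref{eq_bound} tends to $\frac\pi2|\nu(z_0)|$ and the right hand side tends to zero. Hence $\nu_1=\nu_2$.

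Finally, $(f,g)$ solves \eqref{eq_dirac} exactly when $(\bar g,\bar f)$ solves the system with $(\mu,\nu)$ replaced by $(\bar\nu,\bar\mu)$. The same argument therefore gives $\mu_1=\mu_2$.
\end{proof}

We turn to Theorem \ref{thm_main}. The hypothesis will be used only in the following form.

\textbf{Property E.} Let $O\supset\overline\Omega$ be open, and let $u_1\in H^1_{\loc}(O)$ solve $L_1u_1=0$. Then there is $u_2\in H^1_{\loc}(O)$ with $L_2u_2=0$ and $u_2=u_1$ in $O\setminus\Omega$.

To see this, replace $u_1$ in $\Omega$ by a solution of $L_2u_2=0$ with the same Cauchy data. Equality of the traces gives $u_2\in H^1_{\loc}(O)$. Equality of the conormal derivatives shows that $u_2$ is a weak solution in $O$. The same argument applies if we add to both operators a term $Y\cdot\nabla$, where $Y$ is smooth, matrix-valued and compactly supported in $\C\setminus\overline\Omega$. Property E also passes to the operators $\overline{L_j}$ with complex conjugate coefficients.

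\textbf{Step 1. Isothermal coordinates.} By the measurable Riemann mapping theorem, there is a unique quasiconformal homeomorphism $F_j$ of $\C$ such that
\[
DF_j\,\sigma_j\,DF_j^T=J_jI\quad\text{a.e.},\qquad F_j(z)=z+\mathcal O(1/z)\quad\text{as}\quad z\to\infty,
\]
where $J_j=\det DF_j$; see \cite[Chapter 5]{AIM} and \cite{APL}. It is conformal outside $\overline\Omega$. Quasiconformal maps preserve null sets, and composition with them preserves $H^1_{\loc}$.

Let $L_j'$ be the operator with the form $(u,\varphi)\mapsto\B_j(u\circ F_j,\varphi\circ F_j)$. Its principal part is $-\Delta$. Its other coefficients are
\[
V_j'=(J_j^{-1}DF_jV_j)\circ F_j^{-1},\quad W_j'=(J_j^{-1}DF_jW_j)\circ F_j^{-1},\quad q_j'=(J_j^{-1}q_j)\circ F_j^{-1}.
\]
Since $|DF_j|^2\le CJ_j$, we have
\begin{equation}\label{eq_qc}
\int\big(|V_j'|^s+|W_j'|^s+|q_j'|^{s/2}\big)\le C\int_\Omega\big(|V_j|^s+|W_j|^s+|q_j|^{s/2}\big)J_j^{1-s/2}.
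\end{equation}
The derivatives of a quasiconformal map are locally integrable to some power greater than $2$, see \cite[Chapter 5]{AIM}. Applied to $F_j^{-1}$, this gives $J_j^{-\delta}\in L^1_{\loc}$ for some $\delta>0$. By H\"older's inequality, \eqref{eq_qc} is finite for some $s\in(2,p]$. If $\sigma_1=\sigma_2=I$, then $F_j(z)=z$ and we take $s=p$. From now on we apply Section \ref{sec_CGO} and Proposition \ref{prop_dirac} with $s$ in place of $p$.

\textbf{Step 2. Nondegeneracy.} This step is not needed when $m=1$. By Lemma \ref{lem_modify}, each $L_j'$ becomes nondegenerate after the addition of a smooth first order term with compact support in a neighbourhood of infinity. Pulling this term back by $F_j$, we obtain a term $Y_j\cdot\nabla$, with $Y_j$ smooth and compactly supported in $\C\setminus\overline\Omega$.

Now add $((1-\theta)Y_1+\theta Y_2)\cdot\nabla$, with $\theta\in\C$, to both $L_1$ and $L_2$. The four operators \eqref{eq_nondeg} associated with the new $L_1'$ and $L_2'$ are compact perturbations of the identity, and are affine in $\theta$. Two of them are invertible at $\theta=0$, and the other two at $\theta=1$. By the analytic Fredholm theorem, all four are invertible for $\theta$ outside a discrete set.

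We fix such a $\theta$ and keep the notation $L_j$, $L_j'$. Property E still holds, and $L_1'$, $L_2'$ are nondegenerate. The added term will cancel in \eqref{eq_equiv}, as $\Phi$ and $G$ will be trivial outside $\Omega$.

\textbf{Step 3. The exponentially growing solutions agree outside $\Omega$.} Let $U_{j,\tau}=e^{\tau z}M_{j,\tau}$ be the solutions given by Proposition \ref{prop_linear} for $L_j'$. Apply Property E, with $O=\C$, to the columns of $U_{1,\tau}\circ F_1$. We obtain a matrix solution $\widetilde U$ of $L_2(\widetilde U)=0$ which equals $U_{1,\tau}\circ F_1$ outside $\Omega$. Since $F_1-F_2\to0$ at infinity, we have $e^{-\tau F_2}\widetilde U\to I$. The uniqueness in Proposition \ref{prop_linear} gives $\widetilde U=U_{2,\tau}\circ F_2$. Thus, by continuity,
\begin{equation}\label{eq_match}
e^{\tau F_1}\,(M_{1,\tau}\circ F_1)=e^{\tau F_2}\,(M_{2,\tau}\circ F_2)\quad\text{on}\quad\C\setminus\Omega.
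\end{equation}
It follows that, for each $z\notin\Omega$, the function $e^{\tau(F_1(z)-F_2(z))}$ stays bounded as $\tau\to\infty$ in every direction. Hence $F_1=F_2$ on $\C\setminus\Omega$. This way of finding isothermal coordinates goes back to \cite{Sy}, see also \cite{APL}.

In particular $F_1(\Omega)=F_2(\Omega)=:\Omega'$, and Property E holds for $L_1'$, $L_2'$ and $\Omega'$. By \eqref{eq_match}, we have $M_{1,\tau}=M_{2,\tau}$ outside $\Omega'$. Let $a_j,b_j$ be associated with $L_j'$ as in \eqref{eq_ab}, and let $|\tau|\to\infty$. Then repeat the argument for the conjugate operators $\overline{L_j'}$, which are also nondegenerate, and for which $\overline{b_j}$ takes the place of $a_j$. We obtain $P_j,Q_j\in W^{1,s}_{\loc}(\C;\GL_m)$ such that
\begin{equation}\label{eq_PQ}
\db P_j=a_jP_j,\qquad\p Q_j=b_jQ_j,\qquad P_1=P_2\ \text{ and }\ Q_1=Q_2\ \text{ outside }\Omega'.
\end{equation}

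\textbf{Step 4. Reduction to a Dirac system.} Fix one large $\tau$ and write $U_j=U_{j,\tau}$. Then $U_j\in W^{1,s}_{\loc}(\C;\GL_m)$, $L_j'(U_j)=0$, and $U_1=U_2$ outside $\Omega'$. By Lemma \ref{lem_conj},
\begin{equation}\label{eq_pure}
U_j^{-1}L_j'U_j=-4\big(\p\db-\tilde a_j\p-\tilde b_j\db\big),
\end{equation}
where $\tilde a_j=a_j^{U_j}$ and $\tilde b_j=b_j^{U_j}$ belong to $L^s_{\loc}$. The operators \eqref{eq_pure} have Property E, and they have no zeroth order term. Put $\tilde P_j=U_j^{-1}P_j$ and $\tilde Q_j=U_j^{-1}Q_j$. By \eqref{eq_abU} and \eqref{eq_PQ},
\begin{equation}\label{eq_PQt}
\db\tilde P_j=\tilde a_j\tilde P_j,\qquad\p\tilde Q_j=\tilde b_j\tilde Q_j,\qquad\tilde P_1=\tilde P_2\ \text{ and }\ \tilde Q_1=\tilde Q_2\ \text{ outside }\Omega'.
\end{equation}
Let $B$ be any disc containing $\overline{\Omega'}$, and define
\[
\mu_j=\tilde P_j^{-1}\tilde b_j\tilde Q_j,\qquad\nu_j=\tilde Q_j^{-1}\tilde a_j\tilde P_j.
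\]
These matrices belong to $L^s(B)$.

As in \cite{BU} and \cite{CY}, we pass to a system for the gradient. Let $(f,g)\in W^{1,s}(B)$ solve \eqref{eq_dirac} with $\mu_1,\nu_1$. Then
\[
\db(\tilde P_1f)=\tilde a_1\tilde P_1f+\tilde b_1\tilde Q_1g=\p(\tilde Q_1g).
\]
Since $B$ is simply connected, there is $w_1\in W^{2,s}(B)$ with $\p w_1=\tilde P_1f$ and $\db w_1=\tilde Q_1g$. It is annihilated by the operator \eqref{eq_pure} with $j=1$. Property E gives a function $w_2$, annihilated by the operator with $j=2$, which equals $w_1$ in $B\setminus\Omega'$. By interior regularity, $w_2\in W^{2,s}(B)$. The pair
\[
(\tilde P_2^{-1}\p w_2,\ \tilde Q_2^{-1}\db w_2)
\]
solves \eqref{eq_dirac} with $\mu_2,\nu_2$. By \eqref{eq_PQt}, it equals $(f,g)$ near $\p B$. Proposition \ref{prop_dirac} therefore yields $\mu_1=\mu_2$ and $\nu_1=\nu_2$.

\textbf{Step 5. Conclusion.} The equations in \eqref{eq_PQt} can be written as $\db\tilde P_j=\tilde Q_j\nu_j$ and $\p\tilde Q_j=\tilde P_j\mu_j$. Hence
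\[
\db(\tilde P_1-\tilde P_2)=(\tilde Q_1-\tilde Q_2)\nu_1,\qquad\p(\tilde Q_1-\tilde Q_2)=(\tilde P_1-\tilde P_2)\mu_1.
\]
Both differences have compact support in $B$. Apply Lemma \ref{lem_ucp} to the vector formed by the entries of $\tilde P_1-\tilde P_2$ and the conjugates of the entries of $\tilde Q_1-\tilde Q_2$. It shows that both differences vanish. By \eqref{eq_PQt}, we get $\tilde a_1=\tilde a_2$ and $\tilde b_1=\tilde b_2$ in $B$, and hence in $\C$.

The two operators \eqref{eq_pure} thus coincide. In other words,
\[
L_2'=(G')^{-1}L_1'G',\qquad G'=U_1U_2^{-1},
\]
and $G'=I$ outside $\Omega'$. Put $\Phi=F_2^{-1}\circ F_1$ and $G=G'\circ F_1$. These are trivial outside $\Omega$. Changing variables back, we obtain \eqref{eq_equiv} with integrals over $\R^2$, and the contributions of $\R^2\setminus\Omega$ cancel. The argument used for \eqref{eq_qc}, now applied to $F_1^{-1}$ and $\nabla G'$, shows that $G\in W^{1,s}_{\loc}$ after a further decrease of $s>2$. No decrease is needed if $\sigma_1=\sigma_2=I$. If $\sigma_1=\sigma_2$, then $F_1=F_2$ and $\Phi$ is the identity. Theorem \ref{thm_main} is proved.

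For the corollaries we record what $L_2=G^{-1}L_1G$ means when $\sigma_j=I$. Apply \eqref{eq_conj} to $L_1$ with $U=G$, and to $L_2$ with $U=I$. Taking $w$ constant and then linear, we find that in $\R^2$,
\begin{equation}\label{eq_coeff}
V_2+W_2=G^{-1}(V_1+W_1)G-2G^{-1}\nabla G,\qquad q_2+\nabla\cdot W_2=G^{-1}L_1(G).
\end{equation}

\textbf{Proof of Corollary \ref{cor_magnetic}.} Here $V_j+W_j=-2iA_j$, so the first identity in \eqref{eq_coeff} is the asserted relation between $A_1$ and $A_2$. It says that $(\nabla+iA_1)G=G(\nabla+iA_2)$ as operators, and therefore $G^{-1}H_{A_1,0}G=H_{A_2,0}$. Subtracting this from $G^{-1}H_{A_1,q_1}G=H_{A_2,q_2}$ gives $q_2=G^{-1}q_1G$.

If the $A_j$ are Hermitian, then $\nabla G=i(GA_2-A_1G)$ shows that $Z=GG^*-I$ satisfies $\nabla Z=-i[A_1,Z]$. Since $Z$ has compact support, Lemma \ref{lem_ucp} gives $Z=0$. If $m=1$, then $G^{-1}\nabla G$ is locally the gradient of $\log G$, so its curl vanishes. This proves the corollary.

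\section{Proofs of Corollary \ref{cor_drift} and Corollary \ref{cor_fluid}}\label{sec_fluid}

The separation of frequencies below is that of \cite{AN} and \cite[Section 4]{Liu}. Since \eqref{eq_coeff} holds in the whole plane, we need neither boundary determination nor connectedness of $\p\Omega$. The following fact takes the place of the maximum principle.

\begin{lem}\label{lem_field}
Let $\Theta\in L^p(\R^2;\C^2)$ have compact support. Suppose that $\curl\Theta=0$ and $\nabla\cdot\Theta=K\cdot\Theta$ for some $K\in L^p(\R^2;\C^2)$. Then $\Theta=0$.
\end{lem}

\begin{proof}
Put $Z=(\Theta^1-i\Theta^2,\overline{\Theta^1}-i\overline{\Theta^2})$. Then $|Z|^2=2|\Theta|^2$ and $2\db Z=(\nabla\cdot\Theta,\overline{\nabla\cdot\Theta})$, so Lemma \ref{lem_ucp} applies.
\end{proof}

Let $m=1$ and $L_j=-\Delta+V_j\cdot\nabla+q_j$, where $V_j=-2iA_j$, and suppose that $C_{L_1}=C_{L_2}$. By \eqref{eq_coeff}, we have $G^{-1}\nabla G=\frac12(V_1-V_2)$ and
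\[
q_2=q_1+V_1\cdot\frac{\nabla G}G-\nabla\cdot\frac{\nabla G}G-\frac{\nabla G}G\cdot\frac{\nabla G}G.
\]
With all coefficients extended by zero, it follows that in $\R^2$,
\begin{equation}\label{eq_scalar}
\begin{gathered}
\curl(V_1-V_2)=0,\\
\tfrac12\nabla\cdot(V_1-V_2)-\tfrac14(V_1+V_2)\cdot(V_1-V_2)=q_1-q_2.
\end{gathered}
\end{equation}

\textbf{Proof of Corollary \ref{cor_drift}.} If $q_1=q_2$, then Lemma \ref{lem_field} applies directly to $V_1-V_2$. If the coefficients $A_j$, $q_j$ are real, the imaginary part of the second equation in \eqref{eq_scalar} is $\nabla\cdot(A_1-A_2)=0$. Lemma \ref{lem_field} then gives $A_1=A_2$, and \eqref{eq_scalar} gives $q_1=q_2$.

\textbf{Proof of Corollary \ref{cor_fluid}.} We have $V_j=R_j-2i\omega\beta_j$, where $R_j=\nabla\log\rho_j$ and $\beta_j=v_j/c_j^2$ in $\Omega$. These fields, and the functions $c_j^{-2}$ and $\alpha_j/c_j$, are extended by zero. Taking real and imaginary parts in \eqref{eq_scalar}, we see that $R_1-R_2$ and $\beta_1-\beta_2$ are curl free. Moreover, at each of the given frequencies,
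\begin{gather}
\tfrac12\nabla\cdot(R_1-R_2)-\tfrac14(|R_1|^2-|R_2|^2)+\omega^2\big(|\beta_1|^2+c_1^{-2}-|\beta_2|^2-c_2^{-2}\big)=0,\label{eq_re}\\
\nabla\cdot(\beta_1-\beta_2)-(R_1\cdot\beta_1-R_2\cdot\beta_2)=2\Big(\frac{\alpha_1}{c_1}-\frac{\alpha_2}{c_2}\Big).\label{eq_im}
\end{gather}

In case (i) we have $R_1=R_2$ by assumption. In cases (ii) and (iii), two frequencies in \eqref{eq_re} give
\[
\nabla\cdot(R_1-R_2)=\tfrac12(R_1+R_2)\cdot(R_1-R_2),
\]
so $R_1=R_2$ by Lemma \ref{lem_field}. In all cases, therefore, $\rho_1/\rho_2$ is constant, and \eqref{eq_re} becomes
\begin{equation}\label{eq_speed}
|\beta_1|^2+c_1^{-2}=|\beta_2|^2+c_2^{-2}.
\end{equation}

The left hand side of \eqref{eq_im} is now a bounded function $d$, which does not depend on $\omega$ and vanishes outside $\Omega$. In cases (i) and (ii) we have $d=0$. In case (iii), for almost every $x\in\Omega$ the function
\[
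y\mapsto d(x)-2\frac{\alpha_{0,1}(x)}{c_1(x)}e^{\zeta_1(x)y}+2\frac{\alpha_{0,2}(x)}{c_2(x)}e^{\zeta_2(x)y}
\]
vanishes at the three points $y=\log\omega$. By Rolle's theorem, a real exponential sum with at most three exponents and three distinct real zeros is identically zero. Since $\zeta_j(x)\ne0$, we get $d(x)=0$, and $\alpha_1/c_1=\alpha_2/c_2$ at every frequency.

In all cases, then, $\nabla\cdot(\beta_1-\beta_2)=R_1\cdot(\beta_1-\beta_2)$, and Lemma \ref{lem_field} gives $\beta_1=\beta_2$. Now \eqref{eq_speed} yields $c_1=c_2$. Hence $v_1=v_2$ and $\alpha_1=\alpha_2$, which finishes the proof.

\appendix
\section{Cauchy--Riemann systems with $L^p$ coefficients}\label{sec_app}

The first two lemmas are forms of the classical similarity principle; compare \cite{AGTU}. We include the proofs. As before, $p>2$.

\begin{lem}\label{lem_frame}
Let $a\in L^p(\C;\C^{N\times N})$. There is $P\in W^{1,p}_{\loc}(\C;\GL_N)$ with $\db P=aP$.
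\end{lem}

\begin{proof}
On a disc $B_l$ of radius $\delta$, the operator $w\mapsto T(aw)$ has norm at most $C\delta^{1-2/p}\|a\|_{L^p}$ on $C(\overline{B_l})$. For small $\delta$, the equation $P_l=I+T(aP_l)$ therefore has a solution with $\|P_l-I\|_{L^\infty}<1$. It belongs to $W^{1,p}(B_l;\GL_N)$ and satisfies $\db P_l=aP_l$.

Cover $\C$ by such discs. The functions $P_l^{-1}P_k$ are holomorphic on the overlaps, and so they define a holomorphic vector bundle. Every holomorphic vector bundle on a noncompact Riemann surface is holomorphically trivial \cite[Theorem 30.4]{Fo}. Thus $P_l^{-1}P_k=h_lh_k^{-1}$ for some holomorphic $h_l:B_l\to\GL_N$. The function $P$ which equals $P_lh_l$ on $B_l$ is the required solution.
\end{proof}

\begin{lem}\label{lem_ucp}
Let $Z\in L^2(\C;\C^N)$ have compact support. Suppose that $\db Z\in L^1$ and $|\db Z|\le k|Z|$ for some $k\in L^p(\C)$. Then $Z=0$.
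\end{lem}

\begin{proof}
Put $a=(\db Z)Z^*/|Z|^2$ where $Z\ne0$, and $a=0$ elsewhere. Then $a\in L^p$ and $\db Z=aZ$. Let $P$ be given by Lemma \ref{lem_frame}. The product rule, justified by mollifying $Z$, gives $\db(P^{-1}Z)=0$. An entire function with compact support is zero.
\end{proof}

\begin{lem}\label{lem_modify}
Let $L$ be as in Section \ref{sec_CGO}, with coefficients supported in $\{|z|\le R\}$. There is a smooth matrix-valued vector field $Y$, compactly supported in $\{|z|>R\}$, such that $L+Y\cdot\nabla$ is nondegenerate.
\end{lem}

\begin{proof}
Let $P$ be given by Lemma \ref{lem_frame} for the matrix $a$ in \eqref{eq_ab}. It is holomorphic for $|z|>R$. Its restriction to a circle is null-homotopic in the connected group $\GL_m$, because it extends to the disc. Hence there is $\tilde P:\C\to\GL_m$ which equals $P$ for $|z|\le R+1$, is smooth for $|z|>R$, and equals $I$ for large $|z|$.

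The function $a^e=(\db\tilde P)\tilde P^{-1}-a$ is smooth and compactly supported in $\{|z|>R\}$. If $w\in C_\infty$ and $\db w=(a+a^e)w$, then $\tilde P^{-1}w$ is entire and tends to zero, so $w=0$. Applying the same construction to $\bar b$ and conjugating, we obtain $b^e$ such that $\p w=(b+b^e)w$ has no nonzero solution in $C_\infty$. We define $Y$ by $Y\cdot\nabla=4(a^e\p+b^e\db)$.
\end{proof}

\end{document}
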